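\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,tikz,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The single-source sandpile on the $F$-lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the scaling limit of the single-source Abelian sandpile on the $F$-lattice. On the empty background, the limit shape is a convex set bounded by eight segments and eight elliptic arcs. The limiting density is constant on each of infinitely many explicit patches and varies continuously on eight ruled regions. On the checkerboard background, the limit is the octagonal pattern predicted by Dhar, Sadhu and Chandra (2009). The same limits hold on the Manhattan lattice. The patches are built from the discrete $z^{-1/2}$ of the critical Ising model. This answers a question of Bou-Rabee.
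\end{abstract}

\maketitle

\section{Introduction}

Call a site $x\in\Z^2$ even or odd according to the parity of $x_1+x_2$. In the \emph{$F$-lattice}, an even site receives an edge from each of its two horizontal neighbors, and an odd site from each of its two vertical neighbors. Every site then has two outgoing edges. The Laplacian is
\[
\Delta u(x)=\sum_{y\to x}\bigl(u(y)-u(x)\bigr).
\]
A site holding at least two chips may \emph{topple}, passing one chip along each outgoing edge. Add $n$ chips at the origin to a background $\eta$, and topple until no site holds more than one chip. The \emph{odometer} $u_n(x)$ counts the topplings at $x$, and the final configuration is
\[
s_n=\eta+n\delta_0+\Delta u_n.
\]
We consider the \emph{empty} background $\eta=0$ and the two \emph{checkerboard} backgrounds, which are the indicators of the even sites and of the odd sites.

In this article we determine the scaling limits of $u_n$ and $s_n$ in closed form.

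\subsection{Background}
The Abelian sandpile was introduced in \cite{BTW,Dhar}. For the square lattice, Pegden and Smart \cite{PS13} proved that the single-source sandpile has a weak-$*$ scaling limit, governed by a nonlinear elliptic equation, the \emph{sandpile PDE}. Levine, Pegden and Smart identified that equation \cite{LPS17} and constructed fractal solutions of it \cite{LPS16}; see \cite{PS20} for a Dirichlet problem on a square. Knowing the equation does not, however, produce the single-source solution, which has a free boundary and infinitely many patches accumulating at the source.

Even the shape of the toppled set is delicate. On the square lattice it is a square when the background has height two \cite{FR}, and \cite[Question 6.2]{HLMPPW} asks whether lower backgrounds lead to regular polygons. Kalinin \cite{Kal} recently proved that every subsequential limit shape has four flat pieces of boundary, and surveys the other partial results.

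The $F$-lattice was studied by Dhar, Sadhu and Chandra \cite{DSC}, following ideas of Ostojic \cite{Ost}. They read the types of patches and their adjacencies from simulations on the checkerboard background, and deduced from this input that the pattern is a regular octagon with exact eightfold symmetry. Deriving the input from the toppling rule remained open \cite[Section 9]{DS}. On the empty background they saw nonperiodic patches in the outermost ring, and noted that their equations no longer close.

Bou-Rabee \cite{BR} then determined the sandpile PDE of the $F$-lattice, and asked whether it could be used to construct the single-source limit. We do so for both the empty and the checkerboard backgrounds.

\subsection{Main results}
Identify $\R^2$ with $\C$ and set
\[
r=\frac{3(\sqrt2-1)}{16},\qquad z_\circ=\frac{16-5\sqrt2}{16}\,\bigl(1+(\sqrt2-1)i\bigr).
\]
For $0\le\tau\le2$ and $0\le\theta\le\pi/4$, define
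\begin{equation}\label{eq:Z}
Z(\tau,\theta)=z_\circ+r\bigl(\tau e^{i\theta}-(1+i)e^{-i\theta}\bigr),
\qquad
\mu(\tau,\theta)=\frac1{\tau+\cos2\theta+\sin2\theta}.
\end{equation}
The curve $Z(2,\cdot)$ is an arc of an ellipse, and $Z(0,\cdot)$ is an arc of a circle.

\begin{theorem}\label{thm:shape}
Let $\eta=0$, and let $\Omega$ be the convex hull of the eight arcs $e^{ij\pi/4}Z(2,\cdot)$, $0\le j\le7$. For each $\epsilon>0$ and all large $n$,
\[
\{x:\dist(x/\sqrt n,\C\setminus\Omega)\ge\epsilon\}\subset\{u_n>0\}\subset\{x:\dist(x/\sqrt n,\Omega)<\epsilon\}.
\]
The boundary of $\Omega$ consists of these eight arcs and eight segments, meeting at sixteen corners. The rightmost segment joins $\bar z_*$ to
\[
z_*:=Z(2,0)=\frac{13-2\sqrt2}{16}+\frac{18\sqrt2-23}{16}\,i.
\]
\end{theorem}

For a checkerboard background, $\Omega$ instead denotes the regular octagon
\[
\Omega=\{z:\Re(e^{-ij\pi/4}z)\le1\text{ for all }j\}.
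\]

We next describe the interior of $\Omega$. Put $\kappa=2$ for the empty background and $\kappa=1$ for a checkerboard. A Gaussian integer $a+bi$ is a \emph{peak} if $a+b\equiv\kappa\pmod2$, and a \emph{pit} otherwise.

Let $\Sigma$ be the double cover of the complex $t$-plane branched at $0$, with coordinate $\zeta=\sqrt t$. Lift to $\Sigma$ the square grid whose vertex set is $\Z[i]$. We write $t(v)$, $\zeta(v)$ for the coordinates of a vertex, and $t(f)$, $\zeta(f)$ for those of the center of a face. The symbol $(a,b)$ denotes the face over $[a,a+1]\times[b,b+1]$ with $\Re\zeta>0$. A vertex with $\Re\zeta>0$ is named by its projection. Let $G$ be the dihedral group of order $16$ generated by multiplication by $e^{i\pi/4}$ and by conjugation. It acts on $\Sigma$ through $\zeta$, and it acts on the plane of the sandpile.

For a face $f$ over $[a,a+1]\times[b,b+1]$, define
\begin{equation}\label{eq:Phi}
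\Phi(f)=\frac4\pi\int_0^{\zeta(f)\infty}\frac{(1-w^2)^a(1+iw^2)^b}{(1+w^2)^{a+1}(1-iw^2)^{b+1}}\,dw,
\end{equation}
where the path is the ray through $\zeta(f)$. When $\|t(f)\|_\infty>2$, we call $f$ an \emph{outer} face and also define
\begin{equation}\label{eq:tPhi}
\tPhi(f)=\frac14\sum_{f'}\Phi(f'),
\end{equation}
where $f'$ runs over the four faces sharing an edge with $f$. We give each relevant face a \emph{mark} in the plane of the sandpile.
\begin{itemize}
\item For a checkerboard background, the mark of $f$ is $\Phi(f)$.
\item For the empty background, the mark of an outer face is $\tPhi(f)$, and the mark of $(1,0)$ is $z_*$. The mark of $(1,1)$ depends on the corner from which it is seen. It is $Z(0,0)$ from $2+i$, it is $Z(0,\pi/4)$ from $1+2i$, and it is the whole arc $Z(0,\cdot)$, run with $\theta$ increasing, from $2+2i$. The other faces with $\|t(f)\|_\infty=3/2$ are marked by $G$-symmetry.
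\end{itemize}
A \emph{patch vertex} is a vertex $v$ with $\|t(v)\|_\infty\ge\kappa$. Let $\gamma_v$ be the closed curve obtained by joining, with segments, the marks of the four faces around $v$ in clockwise order. On the empty background there are also eight \emph{ruled regions}
\[
R_j=e^{ij\pi/4}Z\bigl([0,2]\times[0,\pi/4]\bigr).
\]
See Figure \ref{fig:ring}. Here and below, terms involving $R_j$ are to be omitted for a checkerboard background.

\begin{figure}
\begin{tikzpicture}[scale=6]
\foreach \j in {0,...,7}{
\begin{scope}[rotate=45*\j]
\filldraw[fill=black!55] (.6357,-.1535)--(.6357,.1535)--(.4822,0)--cycle;
\filldraw[fill=black!10] (.6357,.1535)--(.4804,.1535)--(.4822,.1517)--(.4822,0)--cycle;
\filldraw[fill=black!10] (.6357,-.1535)--(.4804,-.1535)--(.4822,-.1517)--(.4822,0)--cycle;
\filldraw[fill=black!55] (.3661,.1517)--(.4822,.1517)--(.4804,.1535) arc (225:180:.1098)--(.4482,.2337)--cycle;
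\draw plot[domain=0:45,variable=\s] ({.5581+.0777*(cos(\s)-sin(\s))},{.2312+.0777*(3*sin(\s)-cos(\s))});
\foreach \s in {9,18,27,36}{
\draw[very thin] ({.5581+.0777*(cos(\s)-sin(\s))},{.2312+.0777*(3*sin(\s)-cos(\s))})--({.5581-.0777*(cos(\s)+sin(\s))},{.2312-.0777*(cos(\s)-sin(\s))});}
\end{scope}}
\fill (0,0) circle (.005);
\node[right] at (.6357,.1535) {$z_*$};
\node[right] at (.6357,0) {$T_2$};
\node[above right] at (.60,.25) {$R_0$};
\end{tikzpicture}
\caption{The outermost layer of the limit on the empty background. Dark patches have density $1$ and light patches have density $1/2$. The ruled regions are drawn with some of their rulings. The remaining patches fill the center.}\label{fig:ring}
\end{figure}

\begin{theorem}\label{thm:density}
Let $\eta$ be the empty background or a checkerboard.
\begin{enumerate}
\item Each $\gamma_v$ is a Jordan curve, bounding a closed \emph{patch} $T_v$. The patches and the regions $R_j$ have disjoint interiors, and their union is $\Omega\setminus\{0\}$.
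\item Apart from the eight patches with a circular side, each patch is a right isosceles triangle or a quadrilateral with angles $\frac\pi4,\frac\pi4,\frac\pi4,\frac{5\pi}4$. All corners have coordinates in $\Q(\sqrt2)$.
\item The functions $z\mapsto s_n(\lfloor\sqrt n z\rfloor)$ converge weakly-$*$ in $L^\infty(\C)$ to
\[
\rho=\begin{cases}
1&\text{on $T_v$, if $t(v)$ is a peak},\\
1/2&\text{on $T_v$, if $t(v)$ is a pit},\\
1-\mu(\tau,\theta)/2&\text{at $e^{ij\pi/4}Z(\tau,\theta)$, if $\eta=0$},\\
1-\kappa/2&\text{outside $\Omega$}.
\end{cases}
\]
\end{enumerate}
\end{theorem}

For checkerboards this is the pattern predicted in \cite{DSC}. For the empty background, the limiting density is not piecewise constant, and the ruled regions sit in the ring where \cite{DSC} observed nonperiodic patches. The theorem concerns densities; we do not identify the microscopic patterns where $\rho<1$.

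The convergence statements in both theorems come from identifying the limiting odometer. For $t\in\C$ and $c\in\R$, let
\[
M(t,c)=\frac12\begin{bmatrix}c+\Re t&\Im t\\ \Im t&c-\Re t\end{bmatrix},\qquad\text{so that}\qquad M(t,c)z=\frac{cz+t\bar z}2.
\]
The eigenvalues are $(c\pm|t|)/2$. A symmetric matrix $A$ is \emph{integer superharmonic} if some $h:\Z^2\to\Z$ satisfies $\Delta h\le0$ and $h(x)=\frac12x\cdot Ax+o(|x|^2)$. We use the following classification, \cite[Theorem 1.1]{BR}:
\begin{equation}\label{eq:BR}
M(t,c)\text{ is integer superharmonic}\iff c+\dist\bigl(t,(1+i)\Z[i]\bigr)\le0.
\end{equation}
After accounting for the background, it leads to the operator
\[
\F\bigl(M(t,c)\bigr)=c-\kappa+\dist\bigl(t,\{\text{peaks}\}\bigr).
\]
Set $A_v=M(t(v),\kappa)$ if $t(v)$ is a peak, and $A_v=M(t(v),\kappa-1)$ if it is a pit. Define a matrix field by
\begin{equation}\label{eq:H}
H=\begin{cases}
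A_v&\text{on $T_v$},\\
M\bigl(i^j(1+i+\mu e^{2i\theta}),\,2-\mu\bigr)&\text{at $e^{ij\pi/4}Z(\tau,\theta)$, if $\eta=0$},\\
0&\text{outside $\Omega$}.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:odometer}
There is a unique $U\in C^{1,1}_{\rm loc}(\C\setminus\{0\})$ that vanishes outside $\Omega$ and satisfies $D^2U=H$ almost everywhere. It is nonnegative, solves $\F(D^2U)=0$ almost everywhere in $\Omega$, and satisfies $U(z)\sim\frac1\pi\log\frac1{|z|}$ as $z\to0$. Moreover,
\[
n^{-1}u_n(\lfloor\sqrt nz\rfloor)\to U(z)\qquad\text{locally uniformly in }\C\setminus\{0\}.
\]
\end{theorem}

\subsection{The Manhattan lattice}
The Manhattan lattice is $\Z^2$ with rows directed alternately left and right, and columns alternately up and down. Simulations in \cite{DSC} showed that its checkerboard pattern is indistinguishable from that of the $F$-lattice. The two sandpiles turn out to be related by an exact correspondence, which gives the following.

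\begin{corollary}\label{cor:manhattan}
On the Manhattan lattice, with the empty or a checkerboard background, the rescaled final configuration converges weakly-$*$ to the same density $\rho$. The rescaled odometer converges to $U/2$ locally uniformly away from the origin. On the empty background, the toppled set satisfies the inclusions of Theorem \ref{thm:shape}.
\end{corollary}

\section{Proof outline and comparison to previous work}

If $|d|=1$, then $M(d,1)$ is the orthogonal projection onto $\R\sqrt d$, and it annihilates $i\sqrt d$. The matrices attached to a pit $p$ and an adjacent peak $p+d$ differ by $M(d,1)$. So two patches with these Hessians can meet along a segment parallel to $i\sqrt d$. This matching rule, and the use of a two-sheeted grid, are due to \cite{DSC}, who obtain from them a discrete Laplace equation for the linear coefficients of the odometer. Discrete analytic functions on such surfaces are studied further in \cite{SD}.

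We take the corners of the patches as the unknowns. The matching rule then says that, up to conjugation and a phase, the corners form an s-holomorphic function in the sense of \cite{CS}. The solution we need is a version of the full-plane spinor of the critical Ising model \cite{CHI15}. Integral formulas like \eqref{eq:Phi} go back to Kenyon \cite{Ken}, and are used for this spinor in \cite[Section 8]{CHI21}. We prove the properties we need directly.

There are then two obstacles. First, a solution of the matching rule might describe overlapping or degenerate patches. We show that every $\gamma_v$ has nonnegative winding number about every point. These winding numbers add up to the indicator of $\Omega$, which forces a tiling.

Second, on the empty background the patch ansatz itself fails. The peaks $\pm1\pm i$ have positive definite matrices, and we replace their patches by regions on which $U$ differs from a quadratic by a developable function. On $R_0$, the Hessian sweeps part of the cone below $M(1+i,2)$, up to the hyperbola where that cone meets the cone below $M(2+2i,2)$. These hyperbolas are the hard part of \eqref{eq:BR}. The region $R_0$ has two real parameters, its position $z_\circ$ on a symmetry axis and its size $r$. They are fixed by two linear equations, which attach it to the function $\tPhi$.

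The passage from the lattice to the PDE follows \cite{PS13}. That paper treats the empty background on the standard lattice $\Z^d$, so we give the argument in full. The steps are as follows.
\begin{enumerate}
\item Section \ref{sec:spinor}: verify the matching rule, the asymptotics and some exact values of the marks.
\item Section \ref{sec:tiling}: prove that the patches tile $\Omega$.
\item Section \ref{sec:global}: integrate $H$ to obtain $U$.
\item Section \ref{sec:convergence}: prove convergence by comparison with dilates of $U$.
\item Section \ref{sec:manhattan}: transfer the results to the Manhattan lattice.
\end{enumerate}

\section{The discrete spinor}\label{sec:spinor}

\subsection{The matching rule}
Define the discrete exponential on $\Z[i]$ by
\[
e_\lambda(a+bi)=\Bigl(\frac{1-\lambda}{1+\lambda}\Bigr)^a\Bigl(\frac{1+i\lambda}{1-i\lambda}\Bigr)^b.
\]
For $d\in\{\pm1,\pm i\}$ we have $e_\lambda(p+d)=e_\lambda(p)(1-\lambda\bar d)/(1+\lambda\bar d)$. Hence, if a face $f$ projects to the square with corners $p$, $p+d$, $p+d'$, $p+d+d'$, then
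\begin{equation}\label{eq:K}
K_\lambda(f)=\frac{e_\lambda(p)}{(1+\lambda\bar d)(1+\lambda\bar d')}
\end{equation}
does not depend on the choice of the corner $p$. The integrand in \eqref{eq:Phi} is $K_{w^2}(f)$.

The rational function $\lambda\mapsto K_\lambda(f)$ is $O(|\lambda|^{-2})$ at infinity. Its poles lie among the points $\lambda\in\{\pm1,\pm i\}$ with $\Re(\lambda\overline{t(f)})<0$. So the integral converges, and its ray may be rotated freely as long as $\Re(w^2\overline{t(f)})>0$. In particular, we may use the ray through the midpoint of any edge of $f$.

\begin{lemma}\label{lem:Phi}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item It commutes with the action of $G$.
\item Suppose two faces share an edge lying over $[p,p+d]$, where $p\in(1+i)\Z[i]$. Then their values differ by a real multiple of $i\sqrt d$.
\item $\Phi(f)\,\overline{\zeta(f)}\to\sqrt{2/\pi}$ as $|t(f)|\to\infty$.
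\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:K}, $K$ is unchanged when both $\lambda$ and $t(f)$ are multiplied by $i$. It is conjugated when both are conjugated.

(2) Let $f_\pm$ be the two faces, corresponding to $d'=\pm id$, and put $\nu=\lambda\bar d$. Then
\[
K_\lambda(f_+)-K_\lambda(f_-)=\frac{2i\nu\,e_\lambda(p)}{(1+\nu)(1+\nu^2)}.
\]
Integrate along the ray through the midpoint of the common edge, with $\lambda=w^2$ and $\nu^{1/2}=w/\sqrt d$. This gives
\[
\Phi(f_+)-\Phi(f_-)=\frac{8i\sqrt d}{\pi}\int e_\lambda(p)\,\frac{\nu^{3/2}}{(1+\nu)(1+\nu^2)}\,\frac{d|w|}{|w|}.
\]
The involution $w\mapsto1/\bar w$ preserves the ray and the measure $d|w|/|w|$, and it conjugates the fraction. It also conjugates $e_\lambda(p)$, because
\[
e_{1/\bar\lambda}(a+bi)=(-1)^{a+b}\,\overline{e_\lambda(a+bi)}.
\]
The integral is therefore real.

(3) By (1), we may assume $f=(a,b)$ with $a,b\ge0$. Write $t(f)=|t|e^{i\beta}$ and $\lambda=se^{i\beta}$, so that
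\[
\Phi(f)=\frac2\pi e^{i\beta/2}\int_0^\infty K_\lambda(f)\,s^{-1/2}\,ds.
\]
Using $(1-y)/(1+y)\le e^{-2y}$ for $0\le y\le1$, we have
\[
\Bigl|\frac{1-\lambda}{1+\lambda}\Bigr|\le\exp\Bigl(-\frac{2s\cos\beta}{1+s^2}\Bigr),\qquad
\Bigl|\frac{1+i\lambda}{1-i\lambda}\Bigr|\le\exp\Bigl(-\frac{2s\sin\beta}{1+s^2}\Bigr).
\]
Since $a\cos\beta+b\sin\beta\ge|t|-1$, it follows that
\[
|K_\lambda(f)|\le\frac{C}{1+s^2}\exp\Bigl(-\frac{2s|t|}{1+s^2}\Bigr).
\]
Thus the range $s\ge1$ contributes $O(|t|^{-3/2})$. On the range $s\le1$, substitute $s=\sigma/|t|$. Then $K_\lambda(f)\to e^{-2\sigma}$ uniformly in $\beta$, with majorant $Ce^{-\sigma}$. So the integral is $(1+o(1))\sqrt{\pi/(2|t|)}$.
\end{proof}

\subsection{Exact values}
Take $f=(2k,0)$ with $k\ge0$, and rotate the ray to the positive axis. Averaging the integrand with its image under $\lambda\mapsto1/\lambda$, and then setting $\lambda=\tan^2(\varphi/2)$, we find
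\[
\Re\Phi(2k,0)=\frac2\pi\int_0^\infty\Bigl(\frac{1-\lambda}{1+\lambda}\Bigr)^{2k}\frac{\lambda^{-1/2}\,d\lambda}{(1+\lambda)(1+\lambda^2)}
=\frac1\pi\int_0^\pi\cos^{2k}\varphi\,d\varphi=\binom{2k}k4^{-k}.
\]
For $0\le b\le a$, Lemma \ref{lem:Phi}(2) reads
\[
\begin{array}{lll}
\Phi(a,b)-\Phi(a,b-1)\in i\R,&\Phi(a,b)-\Phi(a-1,b)\in(1-i)\R&\text{if $a+b$ is even},\\[2pt]
\Phi(a,b)-\Phi(a,b-1)\in\R,&\Phi(a,b)-\Phi(a-1,b)\in(1+i)\R&\text{if $a+b$ is odd}.
\end{array}
\]
By symmetry, $\Phi(a,-1)=\overline{\Phi(a,0)}$, so $\Phi(2k+1,0)$ is real. Also by symmetry,
\[
\Phi(a,a)\in e^{i\pi/8}\R=\bigl(1+(\sqrt2-1)i\bigr)\R.
\]
These relations determine $\Phi$ row by row, starting each row at the diagonal. They show that all values lie in $\Q(\sqrt2,i)$. The first few are
\begin{equation}\label{eq:table}
\begin{aligned}
\Phi(0,0)&=1+(\sqrt2-1)i,&\Phi(1,1)&=2-\sqrt2+(3\sqrt2-4)i,\\
\Phi(1,0)&=2-\sqrt2,&\Phi(2,1)&=\tfrac{15}2-5\sqrt2+(\tfrac32-\sqrt2)i,\\
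\Phi(2,0)&=\tfrac12+(\tfrac32-\sqrt2)i,&\Phi(3,1)&=\sqrt2-1+(10-7\sqrt2)i,\\
\Phi(3,0)&=\sqrt2-1,&\Phi(2,2)&=\tfrac{15}2-5\sqrt2+\tfrac{25\sqrt2-35}2\,i.
\end{aligned}
\end{equation}
Substituting in \eqref{eq:tPhi},
\begin{equation}\label{eq:tvalues}
\tPhi(2,0)=\frac{9-5\sqrt2}4,\qquad\tPhi(2,1)=\frac{9-5\sqrt2}4+\frac{15\sqrt2-20}8\,i.
\end{equation}

The function $\tPhi$ also satisfies parts (1) and (3) of Lemma \ref{lem:Phi}. Since $\arg z_\circ=\pi/8$, we have
\[
e^{i\pi/4}\,\overline{Z(\tau,\theta)}=Z(\tau,\pi/4-\theta).
\]
So the marks are consistent with the stabilizer of the face $(1,1)$, and the whole construction is $G$-equivariant.

Each edge at a patch vertex $v$ separates two consecutive faces around $v$. It therefore corresponds to a straight side of $\gamma_v$, possibly of length zero.

\begin{lemma}\label{lem:sides}
The side of $\gamma_v$ corresponding to an edge from a pit $p$ to a peak $p+d$ is a real multiple of $i\sqrt d$.
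\end{lemma}

\begin{proof}
For a checkerboard, this is Lemma \ref{lem:Phi}(2). Let $\eta=0$. The function $\tPhi$ is an average of four unit translates of $\Phi$, and a unit translation exchanges the two parity classes. This proves the claim for edges between two outer faces.

Up to symmetry, four edges remain. Using \eqref{eq:Z} and \eqref{eq:tvalues}, their sides are as follows.
\[
\begin{array}{c|c|c|l}
\text{pit}&\text{peak}&d&\text{side, up to sign}\\ \hline
1&2&1&z_*-\bar z_*=\frac{18\sqrt2-23}8\,i\\[3pt]
2+i&1+i&-1&z_*-Z(0,0)=2r\\[3pt]
2+i&2&-i&z_*-\tPhi(2,0)=\frac{18\sqrt2-23}{16}\,(1+i)\\[3pt]
2+i&2+2i&i&\tPhi(2,1)-Z(0,0)=\frac{17-12\sqrt2}{16}\,(1-i)
\end{array}
\]
Each is a real multiple of $i\sqrt d$.
\end{proof}

The last two rows of the table are the two linear equations that determine $z_\circ$ and $r$.

\section{Tiling by patches}\label{sec:tiling}

In this section we prove parts (1) and (2) of Theorem \ref{thm:density}.

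\subsection{Winding numbers}
The next lemma is a variant of the index formula for plane hedgehogs \cite{MM}.

\begin{lemma}\label{lem:wind}
Let $\gamma:[0,1]\to\C$ be a closed Lipschitz curve. Let $\alpha:[0,1]\to\R$ be Lipschitz and nonincreasing, with $\alpha(1)=\alpha(0)-\pi$. If $\gamma'\in ie^{i\alpha}\R$ almost everywhere, then $\wind(\gamma,z)\ge0$ for every $z$ not on $\gamma$.
\end{lemma}

\begin{proof}
Write $(\gamma-z)e^{-i\alpha}=h+ik$, and let $\varphi$ be a continuous argument of $h+ik$. The hypothesis gives $h'=\alpha'k$, so
\[
\varphi'=\frac{hk'-\alpha'k^2}{h^2+k^2}\ge-C|\cos\varphi|.
\]
Let $L$ be the largest element of $\frac\pi2+\pi\Z$ with $L\le\varphi(0)$. Gr\"onwall's inequality, applied to $(L-\varphi)_+$, shows that $\varphi\ge L$ throughout. Hence $\varphi(1)-\varphi(0)>-\pi$. The winding number is the integer $(\varphi(1)-\varphi(0)-\pi)/2\pi$, which is therefore greater than $-1$.
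\end{proof}

As we move clockwise around a patch vertex $v$, the vector $d$ of Lemma \ref{lem:sides} turns by $-\pi/2$ from each edge to the next. So $\alpha=\arg\sqrt d$ decreases by $\pi/4$ at each face. We let $\gamma_v$ pause at a point mark while $\alpha$ turns.

For $v=2+2i$, the arc $Z(0,\theta)$ lies between the edges with $d=i$ and $d=1$. Its tangent is parallel to $ie^{i(\pi/4-\theta)}$, so we take $\alpha=\pi/4-\theta$ on it. Lemma \ref{lem:wind} now gives, for every patch vertex,
\[
m_v:=\wind(\gamma_v,\cdot)\ge0.
\]

For the ruled regions, we compute
\begin{equation}\label{eq:dZ}
\partial_\tau Z=re^{i\theta},\qquad\partial_\theta Z=ir\bigl(\tau e^{i\theta}+(1+i)e^{-i\theta}\bigr),\qquad
\partial_\theta Z\cdot ie^{i\theta}=\frac r\mu.
\end{equation}
The Jacobian of $Z$ is thus $r^2/\mu>0$. Let $\partial R_0$ be the image under $Z$ of the positively oriented boundary of the rectangle, and let $\partial R_j$ be its rotations. The winding number $n_j$ of $\partial R_j$ counts preimages under $e^{ij\pi/4}Z$, so $n_j\ge0$.

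We also record the shape of $\Omega$ when $\eta=0$. The arc $Z(2,\cdot)$ runs counterclockwise along an ellipse. By \eqref{eq:dZ}, its outer normal turns from the direction $3+i$ to the direction $2+i$. These lie strictly between $1$ and $1+i$. The segment from $\bar z_*$ to $z_*$ points upward. So the segment, the arc and their rotations form a closed curve that always turns left, with total turning $2\pi$. This curve is convex, has sixteen corners, and equals $\partial\Omega$.

For a checkerboard, \eqref{eq:table} shows that $\partial\Omega$ is the polygon through the marks of the eight faces at the branch point.

\begin{lemma}\label{lem:sum}
Almost everywhere, $\sum_vm_v+\sum_jn_j=1_\Omega$. The sum is locally finite in $\C\setminus\{0\}$, and each term vanishes near $0$.
\end{lemma}

\begin{proof}
For large $N$, let $\ell_N$ be the polygon through the marks of the faces with $\|t(f)\|_\infty=N+\frac12$, taken counterclockwise in $\zeta$. We claim the following identity of $1$-chains:
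\begin{equation}\label{eq:chain}
\sum_{\kappa\le\|t(v)\|_\infty\le N}\gamma_v+\sum_j\partial R_j=\partial\Omega-\ell_N.
\end{equation}
An edge between two vertices in the sum contributes the same side twice, in opposite directions. The edges from level $N$ to level $N+1$ contribute $-\ell_N$. For a checkerboard, the edges to the branch point contribute $\partial\Omega$.

For the empty background, $\partial R_0$ runs from $Z(0,0)$ to $z_*$, along the elliptic arc, on to $Z(0,\pi/4)$, and back along the circular arc. Its two straight sides cancel against sides of $\gamma_{2+i}$ and $\gamma_{1+2i}$. Its circular side cancels against the arc in $\gamma_{2+2i}$. What remains is the elliptic arc, the side of $\gamma_2$ from $\bar z_*$ to $z_*$, and their rotations. This proves \eqref{eq:chain}.

By Lemma \ref{lem:Phi}(3), the loop $\ell_N$ shrinks to $0$ and winds once around it. The curves $\gamma_v$ also shrink to $0$ as $|t(v)|\to\infty$. Taking winding numbers in \eqref{eq:chain} gives the stated identity and local finiteness. For a fixed large $N$, the right side of \eqref{eq:chain} has winding number zero near $0$. Hence so does each of the nonnegative terms on the left.
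\end{proof}

All terms in Lemma \ref{lem:sum} are nonnegative integers. They are therefore indicators of sets that partition $\Omega$ up to a null set. In particular, the local diffeomorphism $Z$ is injective on the open rectangle.

\subsection{The shapes of the patches}
Call $v$ \emph{degenerate} if $\gamma_v$ is a point. Suppose $v$ is nondegenerate and $\gamma_v$ has no circular side. Its four sides lie on lines with four distinct directions, each turned by $-\pi/4$ from the one before.

If two sides vanished, the other two would be nonparallel vectors with sum zero, so all four would vanish. If exactly one side vanishes, then $\gamma_v$ is a right isosceles triangle, with its right angle at the repeated mark.

Suppose no side vanishes. No corner lies on a side that does not contain it as an endpoint, since adjacent sides are not parallel. Opposite sides cannot cross, since this would produce winding numbers of both signs. So $\gamma_v$ is a simple, positively oriented quadrilateral. Its angles are congruent to $\pi/4$ modulo $\pi$ and sum to $2\pi$, so they are $\frac\pi4,\frac\pi4,\frac\pi4,\frac{5\pi}4$.

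When $\eta=0$, the curve $\gamma_{2+2i}$ is symmetric about the line $e^{i\pi/8}\R$. One half of it starts on that line at $\tPhi(2,2)$ and runs horizontally to $\tPhi(2,1)$. It then rises along a short diagonal to $Z(0,0)$, and returns to the line along the arc $Z(0,\theta)$, $0\le\theta\le\pi/8$, on which the imaginary part increases. This half is simple and meets the line only at its ends. So $\gamma_{2+2i}$ is a Jordan curve with five distinct corners.

In every case we obtain the following fact.
\begin{equation}\label{eq:angle}
\begin{minipage}{0.85\textwidth}
If $v$ is nondegenerate and $j\ge1$ of the faces around it have the same point mark $z_0$, then $j\le2$ and $T_v$ has an angle of at least $j\pi/4$ at $z_0$.
\end{minipage}
\end{equation}

\begin{lemma}\label{lem:nondeg}
No patch vertex is degenerate.
\end{lemma}

\begin{proof}
The vertices with $\|t(v)\|_\infty=\kappa$ are nondegenerate, by \eqref{eq:table} and the table in Lemma \ref{lem:sides}. Suppose the set $V$ of degenerate vertices with $\gamma_v=\{z_0\}$ is nonempty for some $z_0$. It is finite by Lemma \ref{lem:Phi}(3). Let $K$ be the set of faces incident to $V$. All of them have mark $z_0$, and all their corners are patch vertices.

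Use the coordinate $t$ to define directions. Sending a vertex to the face northeast of it injects $V$ into $K$. The image misses the two faces below a lowest vertex of $V$, and it misses the face northwest of a leftmost vertex. Hence $|K|\ge|V|+3$.

There are therefore $4(|K|-|V|)\ge12$ pairs consisting of a face of $K$ and one of its corners $v\notin V$. Such a corner is nondegenerate, since one of its marks is $z_0$. By \eqref{eq:angle}, the corresponding patches have total angle at least $3\pi$ at $z_0$. This contradicts the disjointness of their interiors.
\end{proof}

We have shown that each $\gamma_v$ is a Jordan curve and that $m_v=1_{T_v}$ almost everywhere. By Lemma \ref{lem:sum}, the union of the patches and ruled regions avoids $0$, is closed in $\C\setminus\{0\}$, and has full measure in $\Omega$. So it equals $\Omega\setminus\{0\}$. The corners lie in $\Q(\sqrt2,i)$ by Section \ref{sec:spinor}. This proves Theorem \ref{thm:density}(1) and (2).

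\section{Global solutions}\label{sec:global}

We now construct $U$ and prove every claim of Theorem \ref{thm:odometer} except convergence.

\subsection{The ruled regions}
Let $B=M(1+i,2)$, which is positive definite. A direct computation gives
\[
B\bigl(2e^{i\theta}-(1+i)e^{-i\theta}\bigr)=e^{i\theta}.
\]
On $R_0$, consider the vector field
\begin{equation}\label{eq:V}
P\bigl(Z(\tau,\theta)\bigr):=B(Z-z_\circ)-re^{i\theta}=-(2-\tau)\,rBe^{i\theta}.
\end{equation}
By \eqref{eq:dZ}, the component of $dZ$ along $ie^{i\theta}$ is $r\,d\theta/\mu$. The projection onto $ie^{i\theta}\R$ is $M(-e^{2i\theta},1)$. Therefore
\[
DP=B-\mu M(-e^{2i\theta},1)=M(1+i+\mu e^{2i\theta},2-\mu)=H.
\]

\begin{lemma}\label{lem:exist}
There is a unique $U\in C^{1,1}_{\rm loc}(\C\setminus\{0\})$ that vanishes outside $\Omega$ and satisfies $D^2U=H$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\omega=H\,dz$, a $1$-form with values in $\R^2$. On each patch and each ruled region it is closed and smooth up to the boundary. We check that, along each arc in \eqref{eq:chain} other than $\ell_N$, the two adjacent values of $H$ agree on the tangent vector. By symmetry, it is enough to check the following cases.
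\begin{itemize}
\item \emph{A side between two patches.} The matrices differ by $\pm M(d,1)$, and the side is parallel to $i\sqrt d$ by Lemma \ref{lem:sides}.
\item \emph{A vertical side of $\Omega$.} The matrix inside is $M(\kappa,\kappa)$, which annihilates $i$.
\item \emph{The arc $\tau=2$.} Here $P=0$ by \eqref{eq:V}, so $H$ annihilates the tangent.
\item \emph{The arc $\tau=0$.} Here $P=-r(2e^{i\theta}+(1+i)e^{-i\theta})=A_{2+2i}(Z-z_\circ)$. Differentiate along the arc.
\item \emph{The horizontal side $\theta=0$.} Here $H-A_{2+i}=(1-\mu)M(-1,1)$, which annihilates $1$.
\end{itemize}
Let $\phi$ be a test function on $\C\setminus\{0\}$, and take $N$ large. Stokes' theorem writes $\int d\phi\wedge\omega$ as a sum of boundary integrals of $\phi\,\omega$. These cancel as in \eqref{eq:chain}. Thus $\omega$ is closed in the sense of distributions.

Since $\omega$ vanishes outside $\Omega$, it has no period around the origin. It is therefore the differential of a locally Lipschitz vector field that vanishes outside $\Omega$. Since $H$ is symmetric, this field is closed as well, and the same argument shows that it is the gradient of a function $U$ vanishing outside $\Omega$. Uniqueness holds because $\C\setminus\{0\}$ is connected.
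\end{proof}

\subsection{Properties of the solution}
We use a consequence of Jensen's lemma \cite[Lemma A.3]{CIL}. Suppose $U$ is $C^{1,1}$, $q$ is a quadratic polynomial, and $U-q$ has a strict local minimum at $z_0$. Then every neighborhood of $z_0$ contains a set of positive measure on which $D^2U\ge D^2q$. The reverse inequality holds for a strict local maximum.

\begin{lemma}\label{lem:properties}
We have $\F(D^2U)=0$ almost everywhere in $\Omega$, and $\F(0)\le0$. Moreover, $U(z)\sim\frac1\pi\log\frac1{|z|}$ as $z\to0$, and $U\ge0$.
\end{lemma}

\begin{proof}
A pit is at distance $1$ from the nearest peak, so $\F(A_v)=0$ for every $v$. Also $\F(0)=-2$ if $\kappa=2$, and $\F(0)=0$ if $\kappa=1$.

On $R_0$ we have $t=1+i+\mu e^{2i\theta}$ and $\mu(\cos2\theta+\sin2\theta)\le1$. So $t$ lies in the $\ell^1$ unit ball about $1+i$, which is the Voronoi cell of that peak. Hence $\F(H)=(2-\mu)-2+\mu=0$.

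By Lemma \ref{lem:sum}, as $z\to0$ the vertex $v$ with $z\in T_v$ tends to infinity. The patch $T_v$ lies in the convex hull of its marks. Lemma \ref{lem:Phi}(3) therefore gives $t(v)\bar z^2\to2/\pi$. The Hessian of $-\frac1\pi\log|z|$ is $M(2/(\pi\bar z^2),0)$, so
\[
D^2\Bigl(U+\frac1\pi\log|z|\Bigr)=o(|z|^{-2}).
\]
Integrating twice along rays gives the asymptotics of $U$.

Finally, $\det H\le0$ everywhere. On $T_v$ this holds because $|t(v)|\ge\kappa$, and on $R_j$ we have $\det H=-\mu(2-\tau)/2$. Suppose $U$ took a negative value. Then, for small $\epsilon>0$, the function $U-\epsilon|z|^2$ would attain its minimum over a large punctured disk at an interior point $z_0$. Adding $\frac\epsilon2|z-z_0|^2$ makes this minimum strict. Jensen's lemma would give $H\ge\epsilon I$ on a set of positive measure, a contradiction.
\end{proof}

The operator $\F$ is continuous and nondecreasing in the semidefinite order, and $\F(A+sI)=\F(A)+2s$. Consider nonnegative functions on $\C\setminus\{0\}$, and let $q$ range over quadratic polynomials.
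\begin{itemize}
\item A lower semicontinuous $W$ is a \emph{supersolution} if $\F(D^2q)\le0$ whenever $W-q$ has a strict local minimum.
\item An upper semicontinuous $V$ is a \emph{subsolution} if $\F(D^2q)\ge0$ whenever $V-q$ has a strict local maximum at a point where $V>0$.
\end{itemize}
By Lemma \ref{lem:properties} and Jensen's lemma, $U$ is both a subsolution and a supersolution. So is each dilate
\[
U_\sigma(z)=\sigma^2U(z/\sigma),\qquad\sigma>0.
\]

\begin{lemma}\label{lem:comparison}
Let $V$ be a subsolution with bounded support, and let $W$ be a supersolution. If $V-W\to-\infty$ at the origin, then $V\le W$.
\end{lemma}

\begin{proof}
Suppose not. Choose $L$ so that $V$ vanishes for $|z|\ge L-1$, and put $W_\epsilon=W+\epsilon(L^2-|z|^2)$. For small $\epsilon,\delta>0$, the function $V-W_\epsilon$ has a positive maximum on the annulus $\delta\le|z|\le L$. This maximum is not attained on the boundary.

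Maximize $V(z)-W_\epsilon(z')-k|z-z'|^2$ over pairs of points of the annulus. For large $k$, the maximum occurs at interior points, and $V(z)>0$ there \cite[Lemma 3.1]{CIL}. The theorem on sums \cite[Theorem 3.2]{CIL} provides matrices $X\le Y$. Here $X$ belongs to the closure of the second-order superjet of $V$ at $z$, and $Y$ to the closure of the subjet of $W_\epsilon$ at $z'$. Hence
\[
0\le\F(X)\le\F(Y)=\F(Y+2\epsilon I)-4\epsilon\le-4\epsilon,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:positive}
If $\eta=0$, then $U>0$ in the interior of $\Omega\setminus\{0\}$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:comparison} gives $U\le U_\sigma$ for $\sigma>1$. So if $U(z)=0$, then $U(\sigma z)=0$ for all $\sigma>1$. It suffices to show that, on each ray from the origin, $U$ is positive just inside $\partial\Omega$. By symmetry there are three cases.

On $T_2$, we have $U=(\Re z_*-\Re z)^2$. On $R_0$, we have $\nabla U=P$, and integrating \eqref{eq:V} in $\tau$ gives
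\[
U=\tfrac12(2-\tau)^2r^2\,\bigl(e^{i\theta}\cdot Be^{i\theta}\bigr).
\]
Both expressions are positive in the interior of $\Omega$.

The ray through $z_*$ has slope $m\in(0,1)$, so it reaches $z_*$ through $T_{2+i}$. On this patch $U=\frac12(z-z_*)\cdot A_{2+i}(z-z_*)$. Along the ray, this is a positive multiple of $3+2m-m^2>0$.
\end{proof}

\section{Convergence}\label{sec:convergence}

\subsection{Least action and a priori bounds}
Call $w:\Z^2\to\Z_{\ge0}$ \emph{admissible} if $\eta+n\delta_0+\Delta w\le1$. No sequence of legal topplings topples a site $x$ more than $w(x)$ times, as one sees by considering the first time this would happen. So, if some admissible function has finite support, the process stops and $u_n$ is the least admissible function. This is the least action principle \cite{FLP}.

If $w\le w'$ at the in-neighbors of $x$ and $w(x)=w'(x)$, then $\Delta w(x)\le\Delta w'(x)$. This gives a local form of the principle.
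\begin{equation}\label{eq:local}
\begin{minipage}{0.85\textwidth}
Let $X\not\ni0$ be finite, and let $v:\Z^2\to\Z$ satisfy $v\ge0$ and $\eta+\Delta v\le1$ on $X$. If $u_n\le v$ at the sites of $X$ that have an in-neighbor outside $X$, then $u_n\le v$ on $X$.
\end{minipage}
\end{equation}
Indeed, replacing $u_n$ by $\min(u_n,v)$ on $X$ produces an admissible function.

We also need a potential kernel. On the even sites, let $\ka$ be half the potential kernel of the simple random walk with diagonal steps. At an odd site, let $\ka$ be the average of its values at the two vertical neighbors. Then $\Delta\ka=\delta_0$. By \cite[Theorem 4.4.4]{LL},
\[
\ka(x)=\tfrac1\pi\log(1+|x|)+O(1).
\]

The next proof adapts the barrier method of \cite{FLP}.

\begin{lemma}\label{lem:apriori}
The process stops for every $n$. There is a constant $C$ such that, for large $n$, the odometer $u_n$ vanishes when $|x|\ge C\sqrt n$, and for all $x$,
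\[
\Bigl|\frac{u_n(x)}n-\frac1\pi\log_+\frac{\sqrt n}{1+|x|}\Bigr|\le C.
\]
\end{lemma}

\begin{proof}
A function admissible for $n$ is admissible for all smaller values, so we may assume that $n$ is large. Put $k=\lceil\sqrt n\rceil$ and $\|x\|=|x_1|+|x_2|$.

\emph{Step 1: two barriers.} For an integer $N$, let
\[
w_1=\lfloor-n\ka\rfloor-|x|^2+N.
\]
Rounding increases the Laplacian by less than $2$, and $\Delta|x|^2=2$. Hence $\eta+n\delta_0+\Delta w_1\le1$ everywhere.

Next let $\varphi(j)=\lfloor(j_+)^2/4\rfloor$. Its second difference is $1$ at positive odd $j$, and $0$ at all other integers. Given a large integer $L$, choose $R\in\{Lk,Lk+1\}$ so that $\eta(x)=0$ whenever $R+x_1+x_2$ is odd. Each of the four functions $\varphi(R\pm x_1\pm x_2)$ then satisfies $\eta+\Delta(\cdot)\le1$. So does their minimum,
\[
w_2(x)=\varphi(R-\|x\|).
\]

\emph{Step 2: gluing.} Choose $N$ so that $w_1=w_2$ at some site with $\|x\|=\lfloor3k/2\rfloor$. On the annulus $k\le\|x\|\le2k+1$, the oscillation of $w_1$ is $O(n)$, uniformly in $L$. The function $w_2$ drops by at least $cLn$ from level $k+1$ to level $\lfloor3k/2\rfloor$, and by at least $cLn$ again from there to level $2k$. Here $c>0$ is an absolute constant.

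Fix $L$ large. Then $w_1\le w_2$ on levels $k$ and $k+1$, while $w_1\ge w_2$ on levels $2k$ and $2k+1$. Moreover, $w_1\ge0$ for $\|x\|\le2k+1$. It follows that
\[
w=\begin{cases}w_1&\text{if }\|x\|\le k,\\ \min(w_1,w_2)&\text{if }k<\|x\|\le2k,\\ w_2&\text{if }\|x\|>2k\end{cases}
\]
is admissible. The inequality $u_n\le w$ gives termination, the bound on the support, and the upper bound.

\emph{Step 3: the lower bound.} We have
\[
\Delta\bigl(u_n+n\ka-\tfrac12|x|^2\bigr)=s_n-\eta-1\le0.
\]
Apply the minimum principle on the ball of radius $\sqrt n$, using $u_n\ge0$ on its boundary. This gives $u_n+n\ka\ge\frac n\pi\log\sqrt n-Cn$ in the ball. Outside the ball, the lower bound follows from $u_n\ge0$.
\end{proof}

\subsection{Identifying the limit}
Following \cite{BP}, define for $z\ne0$
\[
\overline U(z)=\limsup_{n\to\infty,\ x/\sqrt n\to z}\frac{u_n(x)}n,\qquad
\underline U(z)=\liminf_{n\to\infty,\ x/\sqrt n\to z}\frac{u_n(x)}n.
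\]
These functions are upper and lower semicontinuous, respectively. By Lemma \ref{lem:apriori}, they are finite, have bounded support, and equal $\frac1\pi\log\frac1{|z|}+O(1)$ near the origin.

Each background has an integer-valued quadratic potential $g$ with $\Delta g=\eta-1$. With $g_j(x)=-x_j(x_j+1)/2$, it is given by the following table.
\[
\begin{array}{c|ccc}
\eta&0&1_{\rm even}&1_{\rm odd}\\ \hline
g&g_1+g_2&g_2&g_1\\
D^2g&M(0,-2)&M(1,-1)&M(-1,-1)
\end{array}
\]
Thus $\eta+\Delta v\le1$ is equivalent to $\Delta(v+g)\le0$. By \eqref{eq:BR},
\begin{equation}\label{eq:FBR}
\F(A)\le0\iff A+D^2g\text{ is integer superharmonic}.
\end{equation}

\begin{lemma}\label{lem:viscosity}
The function $\overline U$ is a subsolution, and $\underline U$ is a supersolution.
\end{lemma}

\begin{proof}
Given a quadratic polynomial $q$, a point $z_0\ne0$ and a small $\varrho>0$, let $X$ be the set of sites with $|x/\sqrt n-z_0|\le\varrho$. Call the part where $|x/\sqrt n-z_0|\ge\varrho/2$ the \emph{rim}. Put
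\[
Q(x)=nq(x/\sqrt n)+g(x).
\]
This is a quadratic polynomial with Hessian $A=D^2q+D^2g$.

\emph{Step 1: $\overline U$ is a subsolution.} Suppose $\overline U-q$ has a strict local maximum at $z_0$, with $q(z_0)=\overline U(z_0)>0$, and suppose $\F(D^2q)<0$. For suitably small $\varrho,\delta>0$ and all large $n$, we have $q(x/\sqrt n)\ge2\delta$ on $X$, and $u_n(x)/n\le q(x/\sqrt n)-2\delta$ on the rim.

By \eqref{eq:FBR}, there is an integer-valued $h$ with $\Delta h\le0$ and $h=\frac12x\cdot Ax+o(|x|^2)$. Add to $h-g$ an affine function with integer coefficients to obtain $v$ with
\[
\eta+\Delta v\le1,\qquad v(x)=n\bigl(q(x/\sqrt n)-\delta\bigr)+o(n)\quad\text{uniformly on }X.
\]
By \eqref{eq:local}, $u_n\le v$ on $X$ for all large $n$. Hence $\overline U(z_0)\le q(z_0)-\delta$, a contradiction.

\emph{Step 2: $\underline U$ is a supersolution.} Suppose $\underline U-q$ has a strict local minimum at $z_0$, equal to $0$. Put $f=u_n+g$, so that $\Delta f\le0$ on $X$. For suitably small $\varrho,\delta>0$, there are arbitrarily large $n$ with the following two properties. First, $f-Q\ge3\delta n$ on the rim. Second, $(f-Q)(x_n)\le\delta n$ at a site $x_n$ with $x_n/\sqrt n\to z_0$.

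Since $\Delta(f-Q)\le C$ on $X$, some in-neighbor $x_n'$ of $x_n$ satisfies $(f-Q)(x_n')\le\delta n+C$. The sites $x_n$ and $x_n'$ have opposite parity.

For each even $y\in\Z^2$, the function $x\mapsto Q(x)-Q(x-y)$ is affine. Choose an affine function $l_y$ with integer coefficients that is within $C\sqrt n$ of it on $y+X$. Define
\[
h(x)=\min\{f(x-y)+l_y(x):y\text{ even},\ x-y\in X\}.
\]
Each term equals $Q(x)+(f-Q)(x-y)+O(\sqrt n)$. For every $x$, one of the terms has $x-y\in\{x_n,x_n'\}$. So, for a fixed large $n$, the minimum is never attained with $x-y$ in the rim.

The minimizing $y$ for $x$ therefore also competes at the in-neighbors of $x$. Even translations preserve the lattice, so $\Delta h(x)\le\Delta f(x-y)\le0$. Since $h-Q$ is bounded, $A$ is integer superharmonic. By \eqref{eq:FBR}, $\F(D^2q)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odometer}]
By Lemmas \ref{lem:exist} and \ref{lem:properties}, only convergence remains. Near the origin, $U_\sigma\sim\frac{\sigma^2}\pi\log\frac1{|z|}$. Lemmas \ref{lem:comparison} and \ref{lem:viscosity} therefore give
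\[
U_\sigma\le\underline U\le\overline U\le U_{\sigma'}\qquad\text{whenever }\sigma<1<\sigma'.
\]
Letting $\sigma,\sigma'\to1$ yields $\underline U=\overline U=U$. This is equivalent to locally uniform convergence in $\C\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Parts (1) and (2) were proved in Section \ref{sec:tiling}. For part (3), let $\phi\in C_c^\infty(\C\setminus\{0\})$. The outgoing edges are vertical at even sites and horizontal at odd sites. Summation by parts gives
\[
\frac1n\sum_x\phi\Bigl(\frac x{\sqrt n}\Bigr)\Delta u_n(x)
=\frac1n\sum_{x\text{ even}}\frac{u_n(x)}n\,\phi_{22}\Bigl(\frac x{\sqrt n}\Bigr)
+\frac1n\sum_{x\text{ odd}}\frac{u_n(x)}n\,\phi_{11}\Bigl(\frac x{\sqrt n}\Bigr)+o(1).
\]
By Theorem \ref{thm:odometer}, the right side tends to
\[
\frac12\int U\,(\phi_{11}+\phi_{22})=\frac12\int\phi\,\tr H.
\]
The mean of $\eta$ is $1-\kappa/2$, and \eqref{eq:H} shows that $1-\kappa/2+\frac12\tr H=\rho$. Since $0\le s_n\le1$, the convergence extends to all test functions in $L^1(\C)$.
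\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
The boundary of $\Omega$ was described in Section \ref{sec:tiling}. The first inclusion follows from Lemma \ref{lem:apriori} near the origin. Away from the origin, it follows from Theorem \ref{thm:odometer} and Lemma \ref{lem:positive}.

For the second inclusion, suppose $\dist(x/\sqrt n,\Omega)\ge\epsilon$. Let $X$ be the ball of radius $\epsilon\sqrt n/2$ about $x$. By Theorem \ref{thm:odometer} and the bound on the support, $u_n=o(n)$ on $X$, uniformly in $x$. The function $v(y)=-(g_1+g_2)(y-x)$ is a nonnegative integer function with $\Delta v=1$ and $v(x)=0$. It is at least $c\epsilon^2n$ near the boundary of $X$. So \eqref{eq:local} gives $u_n(x)=0$ for large $n$.
\end{proof}

\section{The Manhattan lattice}\label{sec:manhattan}

\begin{proof}[Proof of Corollary \ref{cor:manhattan}]
The Manhattan lattice is the directed line graph of the $F$-lattice, a relation that goes back to Kasteleyn \cite{Kas}. To see it, place a vertex at the midpoint of each edge $(y,x)$, and join it to the two edges leaving $x$. The midpoints form a square lattice of spacing $1/\sqrt2$, rotated by $\pi/4$. Its lines are directed alternately.

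Given a configuration on the $F$-lattice, define its \emph{lift} by giving each edge the height of its tail. The empty and checkerboard backgrounds lift to the empty and checkerboard backgrounds of the Manhattan lattice. Toppling both edges with tail $y$ has the same effect on a lift as toppling $y$ has on the original configuration.

By symmetry, we may take the source to be an edge $e_0=(y_0,0)$. Suppose first that $n=2m$. Toppling $e_0$ exactly $m$ times produces the lift of $\eta+m\delta_0$. The final configuration is therefore the lift of $s_m$, and each edge $(y,x)\ne e_0$ topples $u_m(y)$ times.

Now let $n$ be arbitrary. The number of topplings at an edge is half the total number of chips it starts with or receives, rounded down. Two edges with the same tail $y\ne y_0$ have the same initial height and the same in-neighbors. So they topple the same number of times, which we call $v_n(y)$. By monotonicity in $n$,
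\[
u_{\lfloor n/2\rfloor}(y)\le v_n(y)\le u_{\lceil n/2\rceil}(y).
\]
Away from a bounded neighborhood of the source, the final configuration is the lift of $\eta+\Delta v_n$.

Theorems \ref{thm:shape} and \ref{thm:odometer} thus apply to $v_n$ with $n/2$ in place of $n$, and so does the summation by parts in the proof of Theorem \ref{thm:density}. A distance $\sqrt{n/2}$ in the $F$-lattice is a distance $\sqrt n$ in Manhattan units. Finally, $U$, $\rho$ and $\Omega$ are invariant under rotation by $\pi/4$.
\end{proof}

\end{document}
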